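\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ub}{\bar U}
\newcommand{\ub}{\bar u}
\newcommand{\tb}{\bar\theta}
\newcommand{\wb}{\bar w}
\newcommand{\hs}{h^\sharp}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}
\newcommand{\br}{\mathbf r}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ls}{\lesssim}

\title[Inviscid limit to a shock for the Navier--Stokes--Fourier system]{Stability of a Riemann shock under large perturbations in the inviscid limit of the Navier--Stokes--Fourier system with radiation}
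\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weak entropy shock of the one-dimensional full Euler system is stable, and hence unique, among inviscid limits of the Navier--Stokes--Fourier system. The gas is general, except that its internal energy must contain a radiative part, which may be arbitrarily small. The perturbations may be arbitrarily large, and no uniform pointwise bound is assumed on the density, velocity or temperature. Earlier results of this kind rely on a diffusion of the density, which the Navier--Stokes--Fourier system does not have. We apply the method of $a$-contraction with shifts only on a bounded interval around the shock. Outside this interval, we truncate the viscous profile at a radius that depends on time, and we control the error by the transport of relative entropy.
\end{abstract}

\maketitle
\tableofcontents

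\section{Introduction}
We are concerned with the limit $\nu\to0$ in the Navier--Stokes--Fourier (NSF) system on the line:
\begin{equation}\label{NSF}
\begin{cases}
\rho_t+(\rho u)_x=0,\qquad x\in\R,\quad t>0,\\
(\rho u)_t+(\rho u^2+p)_x=\nu(\mu u_x)_x,\\
E_t+((E+p)u)_x=\nu(\kappa\theta_x+\mu uu_x)_x.
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$, and $E=\rho(e+u^2/2)$. With $U=(\rho,\rho u,E)$, we write \eqref{NSF} as $U_t+f(U)_x=\nu F_x$, where $F=(0,\mu u_x,\kappa\theta_x+\mu uu_x)$. For $\nu=0$ this is the full Euler system.

\medskip
\noindent$\bullet$ {\bf Constitutive relations:} The pressure $p$, the internal energy $e\ge0$ and the entropy $s$ are smooth functions of $(\rho,\theta)\in(0,\infty)^2$ such that
\begin{gather}
\theta\,ds=de+p\,d(1/\rho),\qquad p_\rho>0,\qquad e_\theta>0,\label{gibbs}\\
|p|+\theta^3\le C(1+\rho+\rho e).\label{growth}
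\end{gather}
The coefficients $\mu,\kappa$ are smooth functions of $\theta$ and, for some $\beta\ge2$,
\begin{equation}\label{coef}
C^{-1}\le\mu\le C(1+\theta),\qquad C^{-1}(1+\theta^\beta)\le\kappa\le C(1+\theta^\beta).
\end{equation}
These assumptions are modeled on those of Feireisl and Novotn\'y \cite{FN}. The main example is the ideal gas with radiation,
\begin{equation}\label{rad}
p=R_0\rho\theta+\frac\alpha3\theta^4,\qquad e=c_v\theta+\frac{\alpha\theta^4}{\rho},\qquad R_0,c_v,\alpha>0.
\end{equation}

\noindent$\bullet$ {\bf Riemann shock:} The characteristic speeds are $u$ and $u\pm c$, where $c^2=p_\rho+\theta p_\theta^2/(\rho^2e_\theta)$. Let $(U_-,U_+,\sigma)$ be a shock of the first or third family, satisfying the Rankine--Hugoniot and Lax conditions. Its strength $\delta>0$ is the drop of the corresponding characteristic speed across it. We set $U^s(x)=U_\pm$ for $\pm x>0$, so that $U^s(x-\sigma t)$ solves the Euler system.

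\medskip
\noindent$\bullet$ {\bf Relative entropy:} Let $\eta(U)=-\rho s$ and $w=\nabla\eta$. The last two components of $w$ are $u/\theta$ and $-1/\theta$. We measure perturbations by
\[
\eta(U|V)=\eta(U)-\eta(V)-w(V)\cdot(U-V)\ge0.
\]

\noindent$\bullet$ {\bf Strong solutions:} Fix a smooth function $V(x)$ equal to $(\rho_\pm,u_\pm,\theta_\pm)$ for $\pm x\ge1$. A solution of \eqref{NSF} on $[0,T]$ is called strong if
\[
(\rho,u,\theta)-V\in C([0,T];H^1(\R)),\qquad (u,\theta)_{xx}\in L^2((0,T)\times\R),\qquad \inf\rho>0,\quad\inf\theta>0.
\]
None of these norms or bounds enters our estimates.

\subsection{Main Result}
\begin{theo}\label{thm}
Assume \eqref{gibbs}--\eqref{coef}, and fix a state $U_\flat$ at which the fields $u\pm c$ are genuinely nonlinear. There exist $\delta_0,C>0$ with the following property. Let $(U_-,U_+,\sigma)$ be a shock as above, with $|U_\pm-U_\flat|\le\delta_0$. Let $\nu,T>0$, let $U$ be any strong solution of \eqref{NSF} on $[0,T]$, and set
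\[
\cE_0=\int_\R\eta(U(0,x)|U^s(x))\,dx,\qquad \cE=\cE_0+\nu.
\]
Then there is a $C^1$ shift $X$ with $X(0)=0$ such that, for all $t\le T$,
\begin{align}
\int_\R\eta\big(U(t,x)\,|\,U^s(x-\sigma t-X(t))\big)\,dx&\le2\cE_0+C\delta\nu,\label{main1}\\
\int_0^t|\dot X|\,d\tau+\int_\R\eta\big(U(t,x)\,|\,U^s(x-\sigma t)\big)\,dx&\le C\delta^{-5}\big(\cE+\sqrt{t\cE}\big).\label{main2}
\end{align}
Moreover, the following hold.
\begin{enumerate}[\rm(i)]
\item Let $U^\nu$ be strong solutions on $[0,T]$ whose initial relative entropies tend to $\cE_*<\infty$ as $\nu\to0$. Then every weak $L^1_{loc}$ limit point $U^0$ satisfies
\[
\int_\R\Big(\sqrt{1+|U^0(t,x)-U^s(x-\sigma t)|^2}-1\Big)dx\le C\delta^{-5}\big(\cE_*+\sqrt{t\cE_*}\big)\quad\text{for a.e. }t.
\]
If $\cE_*=0$, the whole family converges to $U^s(x-\sigma t)$ in $L^\infty(0,T;L^1_{loc}(\R))$.
\item Let $U$ be a global strong solution, and let $\Ub$ be the viscous profile of Lemma~\ref{lem:profile}. Then $U(t,\cdot+\sigma t+X(t))\to\Ub(\cdot/\nu)$ in $L^1_{loc}(\R)$ as $t\to\infty$.
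\end{enumerate}
\end{theo}

\begin{rem}
\begin{enumerate}
\item The constants $\delta_0$ and $C$ depend only on $U_\flat$ and the constitutive functions. The solutions $U^\nu$ may oscillate, concentrate or approach the vacuum as $\nu\to0$.
\item For \eqref{rad}, genuine nonlinearity holds at least when $\alpha\theta_\flat^3/\rho_\flat$ is small, by continuity from $\alpha=0$. The case $\alpha=0$ itself violates \eqref{growth} and is not covered. We use \eqref{growth} to control the temperature where the density is very small.
\item The theorem concerns every strong solution for as long as it exists. For \eqref{rad} with $\mu$ constant and $\beta\ge8$, strong solutions exist globally for data of any size (Proposition~\ref{prop:ex}), so the result is unconditional. We do not prove global existence for the other constitutive laws.
\end{enumerate}
\end{rem}

\subsection{Previous Results}
The relative entropy method is due to Dafermos \cite{Daf} and DiPerna \cite{DiP}. Leger and Vasseur \cite{LV} and Kang and Vasseur \cite{KV16} extended it to extremal shocks, using shifts and weights. These inviscid results concern bounded solutions with strong traces, and neither property is known for general inviscid limits.

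Kang and Vasseur avoided both hypotheses for the barotropic Navier--Stokes system with a density-dependent viscosity. They proved a contraction estimate for arbitrarily large perturbations of a weak viscous shock \cite{KV21}, and deduced the stability of the Riemann shock among inviscid limits \cite{KVInv}. Later works treat small $BV$ solutions \cite{CKV}, outflow boundaries \cite{MV} and planar shocks \cite{CCVW}. For the full Euler system, Eo, Eun and Kang \cite{EEK} obtained the analogous theorem for limits of Brenner's modification of the NSF system. Both \cite{KV21} and \cite{EEK} use a diffusion term in the equation for the specific volume. It comes from the Bresch--Desjardins effective velocity in the first case, and from Brenner's model in the second.

For the NSF system itself, inviscid limits containing shocks were justified for specially prepared solutions by Wang \cite{Wang} and by Huang, Wang and Yang \cite{HWY}. At fixed viscosity, Kang, Vasseur and Wang \cite{KVW} and Huang, Kang, Lee and Oh \cite{HKLO} applied the $a$-contraction method to small $H^1$ perturbations of composite waves, on the line and on the half-line respectively. See also \cite{KMV} for general systems and \cite{ZZ} for large perturbations of viscous shocks at fixed viscosity. Stability among vanishing dissipation limits of the NSF system was recently proved for entropy waves by Faile, Lacroix-Violet and Vasseur \cite{FLV}. To our knowledge, the corresponding problem for shocks has been open for every equation of state. Theorem~\ref{thm} solves it for weak shocks under \eqref{gibbs}--\eqref{coef}.

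\subsection{Idea of Proof}
By scaling we take $\nu=1$. We then need an estimate that is uniform in time and in the size of the data.

We use the $a$-contraction method, as in \cite{HKLO}. There the boundary cuts the profile at a distance much larger than $1/\delta$ from its center. The weight, the shift and a Poincar\'e-type inequality in the shock variable still control the leading terms on the remaining interval, and the cut leaves an exponentially small discrepancy. Our argument has similar cuts, placed artificially on both sides of the shock. Because the perturbations are large, we use the nonlinear Poincar\'e-type inequality of \cite{KV21}, and a shift modeled on the one in that paper.

The cuts address the first difficulty, which is that the dissipation does not control the density. A very dense lump of gas can lie far out in the tail of the profile, and can move against the weight at almost no cost in dissipation. We therefore let the weight vary only on an interval $[-L,L]$, where its slope is bounded below. Then either the shift dominates all other terms, or the relative entropy on $[-L,L]$ is small.

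The second difficulty is that our cuts travel with the shock. In \cite{HKLO} the shock leaves the boundary, so the discrepancy is integrable in time. Here a fixed cut would produce an error linear in time, which would survive the inviscid limit. To remove it, we use that the gas flows through the shock at a speed of order one. Relative entropy found downstream has recently crossed $[-L,L]$, and relative entropy found upstream will soon cross it, up to errors bounded by the dissipation. Hence, if the good terms are small on a time interval of length comparable to $R$, there is no dense lump within distance $R$, and we can move the cuts out to $R$. The times when this fails have measure at most a power of $R$ times one plus the integral of the good terms. The error at those times is exponentially small in $\delta R$, so it can be absorbed.

\subsection{Organization of the Paper}
Section~\ref{sec:pre} collects facts on the profile and the relative entropy. In Section~\ref{sec:ap} we define the weight and the shift, state the a priori estimate, and deduce Theorem~\ref{thm}. Sections~\ref{sec:core} and~\ref{sec:tail} contain the estimates near the shock and away from it. Global existence is proved in the appendix.

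\section{Preliminaries}\label{sec:pre}
The changes $(t,x)\mapsto(t/\nu,x/\nu)$ and $(x,u)\mapsto(-x,-u)$, and Galilean transformations, preserve the relative entropy density. So from now on $\nu=1$, $\sigma=0$, and the shock is a $1$-shock. We write $A\ls B$ or $A=O(B)$ for bounds with a constant depending only on $U_\flat$ and the constitutive functions, and $A\sim B$ for two-sided bounds. We decrease $\delta_0$ whenever needed.

\subsection{Viscous Shock Wave}
Let $U_*$ be the state with $(\rho_*,\theta_*)=(\rho_-,\theta_-)$ and $u_*=c(\rho_-,\theta_-)$. Then $|U_\pm-U_*|\ls\delta$. Let $H=\nabla^2\eta(U_*)$. Since $Df(U_*)$ has eigenvalues $0,u_*,2u_*$, the symmetric matrix $HDf(U_*)$ is nonnegative, and its kernel is spanned by a vector $\br$. We normalize $\nabla(u-c)\cdot\br=1$, so that $U_+-U_-=-\delta\br+O(\delta^2)$. Let $r_u\neq0$ and $r_\theta$ be the derivatives of $u$ and $\theta$ along $\br$ at $U_*$, and set
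\[
m=\br\cdot H\br>0,\qquad d=\frac{\mu_*r_u^2}{\theta_*}+\frac{\kappa_*r_\theta^2}{\theta_*^2}>0.
\]
The next lemma is classical \cite{Gil,Pego}. We recall its proof to identify the constant.

\begin{lem}\label{lem:profile}
There are a stationary solution $\Ub$ of \eqref{NSF} with $\Ub(\pm\infty)=U_\pm$, and an increasing bijection $\zeta:\R\to(0,1)$ with $\zeta(0)=1/2$, such that
\begin{equation}\label{prof}
\Ub'=-\delta\zeta'(\br+O(\delta)),\qquad\zeta'=\frac{m\delta}{2d}(1+O(\delta))\zeta(1-\zeta),\qquad|\Ub''|\ls\delta|\Ub'|.
\end{equation}
In particular, there is $k\sim1$ such that $\delta|\Ub(y)-U_\pm|+|\Ub'(y)|\ls\delta^2e^{-k\delta|y|}$ for $\pm y\ge0$.
\end{lem}
\begin{proof}
The profile equation $F=f(U)-f(U_-)$ gives $\rho u=M:=\rho_-u_-$ and a planar system for $(u,\theta)$. For $M=\rho_*u_*$, its linearization at $U_*$ has the matrix
\[
\begin{pmatrix}(M^2-\rho^2p_\rho)/(M\mu)&p_\theta/\mu\\ \theta p_\theta/\kappa&Me_\theta/\kappa\end{pmatrix},
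\]
whose determinant is zero and whose trace is positive. The center manifold theorem, with parameter $M$, gives an invariant $C^3$ curve through $U_-$ and $U_+$, which we parametrize by $\zeta=(u_--u)/(u_--u_+)$. For $0\le\zeta\le1$ we have $U_\zeta=-\delta\br+O(\delta^2)$ and $U_{\zeta\zeta}=O(\delta^2)$.

The function $H\br\cdot(f(U)-f(U_-))$ vanishes at $\zeta=0,1$. Its second derivative in $\zeta$ is $m\delta^2+O(\delta^3)$, because $(H\br)^TDf(U_*)=0$ and $H\br\cdot D^2f(U_*)(\br,\br)=m$. So it equals $-\frac12m\delta^2(1+O(\delta))\zeta(1-\zeta)$. On the other hand, $H\br\cdot F=-\delta\zeta'(d+O(\delta))$. This gives the first two relations. Finally, $u'=G(u)$ on the curve, where $G$ is $C^2$ and vanishes at $u_\pm$. Thus $G'=O(\delta)$ and $|\zeta''|\ls\delta\zeta'$.
\end{proof}

\subsection{Relative Entropy}
Given a $C^1$ function $X$, we put $y=x-X(t)$ and evaluate all barred quantities at $y$. We write $\psi=u-\ub$, $\chi=\theta-\tb$, $f(U|\Ub)=f(U)-f(\Ub)-Df(\Ub)(U-\Ub)$, and
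\begin{gather*}
h=\eta(U|\Ub),\qquad q=uh+\frac{\psi(p-\bar p)}{\tb},\qquad\hs=(1+|\psi|+\theta^\beta)h+(1+\theta^2)\psi^2,\\
A=u_x-\frac{\theta}{\tb}\ub',\qquad B=\frac{\theta_x}{\theta}-\frac{\tb'}{\tb},\qquad\cD=\frac\mu\theta A^2+\kappa B^2,\qquad\fd=\frac{\mu u_x^2}\theta+\frac{\kappa\theta_x^2}{\theta^2}.
\end{gather*}

\begin{lem}\label{lem:coer}
Let $\Delta=|(\rho-\bar\rho,\psi,\chi)|$. If $\Delta$ is small, then $h\sim|U-\Ub|^2\sim\Delta^2$. For every $\varepsilon>0$,
\[
1+|U|+|p|+\theta^3\le C_\varepsilon h\qquad\text{if }\Delta\ge\varepsilon.
\]
In particular, $|U-\Ub|+|p-\bar p|\ls h^{1/2}+h$, and there is $c_0>0$ such that $\Delta^2\ls h$ whenever $h\le c_0$.
\end{lem}
\begin{proof}
We argue as in \cite{FN}. With $K(\rho,\theta)=\rho(e-\tb s)$,
\[
\tb h=\tfrac12\rho\psi^2+\big[K(\rho,\theta)-K(\rho,\tb)\big]+\big[K(\rho,\tb)-K(\bar\rho,\tb)-K_\rho(\bar\rho,\tb)(\rho-\bar\rho)\big].
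\]
By \eqref{gibbs}, $K_\theta=\rho e_\theta(1-\tb/\theta)$ and $K_{\rho\rho}(\rho,\tb)=p_\rho/\rho>0$. This gives the first claim, and also $1+\rho+\rho u^2\le C_\varepsilon h$ for $\Delta\ge\varepsilon$. The same two facts, with $2\tb$ in place of $\tb$, give $\rho(e-2\tb s)\ge-C(1+\rho)$. Hence $\rho e=2K-\rho(e-2\tb s)\ls1+\rho+h$, and we conclude by \eqref{growth}.
\end{proof}

It follows that $(1+\theta^2)\psi^2\ls h$ where $|\psi|\le1$, and that $\hs\ls h$ where $|\psi|+|\chi|\le1$. Also, let $V_1,V_2$ be within $O(\delta)$ of $U_*$. The identity $\eta(U|V_1)-\eta(U|V_2)=\eta(V_2|V_1)-(w(V_1)-w(V_2))\cdot(U-V_2)$ gives
\begin{equation}\label{three}
|\eta(U|V_1)-\eta(U|V_2)|\le\tfrac1{10}\eta(U|V_2)+C|V_1-V_2|^2.
\end{equation}

\begin{lem}\label{lem:bal}
Every strong solution satisfies
\begin{equation}\label{bal}
h_t+(q+j)_x=-\cD+\fs,\qquad\fs:=r-\wb'\cdot f(U|\Ub)+\dot X\,\wb'\cdot(U-\Ub),
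\end{equation}
where $j$ and $r$ do not involve $\dot X$, and
\begin{equation}\label{jr}
\begin{gathered}
|q|+|f(U|\Ub)|\ls\hs,\qquad|j|\ls(\cD\hs)^{1/2}+|\Ub'|\hs,\\
|r|\ls|\Ub'|\big((\cD\hs)^{1/2}+\delta\hs\big).
\end{gathered}
\end{equation}
The same identity holds with $U_\pm$ in place of $\Ub$. In that case we write $h_\pm,q_\pm,j_\pm$, and the right-hand side is $-\fd$.
\end{lem}
\begin{proof}
We have $\eta_t+(u\eta+\kappa\theta_x/\theta)_x=-\fd$ and $q=u\eta-\ub\bar\eta-\wb\cdot(f-\bar f)$. Therefore
\[
h_t+\Big(q-\frac{\mu\psi u_x+\kappa\chi\theta_x/\theta}{\tb}\Big)_x=-\wb'\cdot(f-\bar f)+\wb'\cdot F-\fd+\dot X\,\wb'\cdot(U-\Ub).
\]
Add $(\bar\mu\ub'\psi/\tb+\bar\kappa\tb'\chi/\tb^2)_x$ to both sides, and use
\begin{equation}\label{AB}
\psi_x=A+\chi\ub'/\tb,\qquad\chi_x=\theta B+\chi\tb'/\tb.
\end{equation}
We obtain \eqref{bal} with
\begin{align*}
j&=-\frac{\mu\psi A+\kappa\chi B}{\tb}-\frac{\psi\ub'(\mu\theta-\bar\mu\tb)+\chi\tb'(\kappa-\bar\kappa)}{\tb^2},\\
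r&=A\Big(\frac{(\bar\mu-\mu)\ub'}{\tb}+\frac{\mu\psi\tb'}{\tb^2}\Big)+B\frac{\tb'}{\tb}\Big(\bar\kappa-\kappa+(\kappa+\bar\kappa)\frac\chi{\tb}\Big)+r_0,\\
r_0&=\psi\Big(\frac{\mu\theta\ub'\tb'}{\tb^3}+\Big(\frac{\bar\mu\ub'}{\tb}\Big)'\Big)+\chi\Big(\frac{\kappa\tb'^2}{\tb^3}+\frac{\bar\mu\ub'^2}{\tb^2}+\frac1{\tb}\Big(\frac{\bar\kappa\tb'}{\tb}\Big)'\Big)-\wb'\cdot Df(\Ub)(U-\Ub).
\end{align*}
Since $\nabla^2\eta\,Df$ is symmetric and $\bar f'=\bar F'$, we have $\wb'\cdot Df(\Ub)(U-\Ub)=\bar F'\cdot\nabla^2\eta(\Ub)(U-\Ub)$. To first order in $U-\Ub$ this equals
\[
(\bar\mu\ub')'\psi/\tb+\big(\bar\mu\ub'^2+(\bar\kappa\tb')'\big)\chi/\tb^2,
\]
which cancels the linear part of the other terms in $r_0$. Every coefficient in $r_0$ carries a factor $O(|\Ub''|+|\Ub'|^2)=O(\delta|\Ub'|)$. This proves \eqref{jr} for small $\Delta$. Otherwise $h\gtrsim1+|U|+|p|+\theta^3$, and \eqref{coef} gives
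\[
|f(U)|+\mu\theta(1+\psi^2)+\kappa(1+\theta^2)\ls\hs,
\]
from which \eqref{jr} follows again.
\end{proof}

The dissipation controls $u$ and $\theta$ pointwise, even across regions of very low density. We set $D(t)=\int_\R\cD\,dy$.

\begin{lem}\label{lem:osc}
Let $I$ be a bounded interval containing a point $y_0$ with $h(y_0)\le c_0$, and let $\Sigma=h(y_0)+|I|D$. Then
\[
\sup_I(|\psi|+|\chi|)\ls\Sigma^{1/2}+\Sigma,\qquad\sup_I\theta^\beta\ls1+\Sigma,\qquad\int_I\hs\ls(1+\Sigma)\int_Ih.
\]
\end{lem}
\begin{proof}
The function $\tau=(\theta/\tb)^{\beta/2}-1$ satisfies $\tau_y^2\ls\cD$ and $|\chi|\ls|\tau|$. Hence $\sup_I(\tau^2+\chi^2)\ls\Sigma$. By \eqref{AB} and $A^2\ls\theta\cD$,
\begin{equation}\label{psi}
\sup_I\psi^2\ls\Sigma+D\int_I\theta\ls\Sigma(1+\Sigma^{1/2}).
\end{equation}
It remains to bound the integral of $(1+\theta^2)\psi^2$ over $I\cap\{|\psi|\ge1\}$. On this set $1+\theta^2\ls h$. If $\int_Ih\le|I|$, then $\int_I\theta\ls|I|$, so $\sup_I\psi^2\ls\Sigma$ and we are done. If $\int_Ih>|I|$, then $\int_I(1+\theta^3)\ls\int_Ih$. By \eqref{psi} and H\"older's inequality, the integral is then bounded by a constant times
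\[
\Sigma\int_I(1+\theta^2)+D|I|\int_I(1+\theta^3)\ls\Sigma\int_Ih.\qedhere
\]
\end{proof}

\subsection{Poincar\'e-type Inequality}
\begin{lem}[{\cite[Proposition 3.3]{KV21}}]\label{lem:KV}
For every $C_1>0$ there is $b\in(0,1)$ with the following property. If $\int_0^1W^2\le C_1$ and $\sqrt{\zeta(1-\zeta)}\,W_\zeta\in L^2(0,1)$, then
\[
(1+b)\int_0^1W^2+\frac23\int_0^1W^3+b\int_0^1|W|^3-(1-b)\int_0^1\zeta(1-\zeta)W_\zeta^2\le\frac1b\Big(\int_0^1W^2+2\int_0^1W\Big)^2.
\]
\end{lem}

\section{A Priori Estimates and Proof of Main Theorem}\label{sec:ap}
\subsection{Existence of Solutions}
The following result is proved in the appendix. It is not used in the proof of Theorem~\ref{thm}.

\begin{prop}\label{prop:ex}
In the setting of Theorem~\ref{thm}, assume \eqref{rad}, that $\mu$ is constant, and that $\beta\ge8$. If $(\rho_0,u_0,\theta_0)-V\in H^1(\R)$ and $\inf\rho_0,\inf\theta_0>0$, then \eqref{NSF} has a strong solution with these data on every interval $[0,T]$.
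\end{prop}

\subsection{Construction of the Weight Function and the Shift}
Let
\[
\lambda=\delta^{1/20},\qquad L=\frac1{\delta\lambda},\qquad a(y)=1+\int_y^\infty(\lambda\zeta'+\lambda^6\delta)\mathbf 1_{[-L,L]}\,dy'.
\]
Then $1\le a\le1+2\lambda$, and
\begin{equation}\label{aprime}
\lambda^6\delta\le|a'|\ls\lambda\delta,\qquad|\Ub'|\ls\delta\zeta'\le\frac\delta\lambda|a'|\qquad\text{on }[-L,L].
\end{equation}
Note that $e^{-k\delta L/4}$ is smaller than any given power of $\delta$ when $\delta_0$ is small.

Fix a smooth function $0\le\varphi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and put $\varphi_R=\varphi(y/R)$. For $R\ge L$, with $\pm$ denoting the sign of $y$, define
\[
\cH_R(t)=\int_\R a\big(\varphi_Rh+(1-\varphi_R)h_\pm\big)dy,\qquad N_R(t)=\int_{-R}^Rh\,dy,\qquad N=N_L.
\]
Thus $\cH_R$ compares $U$ with the viscous profile for $|y|\le R/2$, and with the end states for $|y|\ge R$.

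\begin{lem}\label{lem:dH}
We have
\begin{equation}\label{dH}
\cH_R'=\dot XY+Z+I_R+O_R,\qquad O_R=O_R^0+\dot XO_R^1,
\end{equation}
where
\begin{gather*}
Y=\int\big(|a'|h+a\varphi_L\wb'\cdot(U-\Ub)\big)dy,\qquad I_R=\int a(\varphi_R-\varphi_L)\fs\,dy,\\
Z=\int\Big(a'(q+j)-a\cD+a\varphi_L\big(r-\wb'\cdot f(U|\Ub)\big)\Big)dy.
\end{gather*}
The terms $O_R^0,O_R^1$ do not involve $\dot X$, and
\begin{equation}\label{OR}
|O_R^1|\ls e^{-k\delta R/2}(R+N_R),\qquad|O_R^0|\ls R^2e^{-k\delta R/2}(1+D)\quad\text{if }N_R\le1.
\end{equation}
Only the second bound requires $N_R\le1$. Moreover, if $R\ge2L$ and $N_R\le1$, then
\begin{equation}\label{jump}
|\cH_R-\cH_{R/2}|\ls Re^{-k\delta R/4}.
\end{equation}
\end{lem}
\begin{proof}
Let $\tilde h=h-h_\pm$ and $\tilde q=q+j-q_\pm-j_\pm$. Then $\cH_R=\int ah-\int a(1-\varphi_R)\tilde h$, and Lemma~\ref{lem:bal} gives \eqref{dH} with
\[
O_R^0=\int a(1-\varphi_R)(\cD-\fd)-\int\big(a(1-\varphi_R)\big)'\tilde q,\qquad O_R^1=\int\big(a(1-\varphi_R)\big)'\tilde h.
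\]
The factor $(a(1-\varphi_R))'$ is bounded and supported in $R/2\le|y|\le R$. Up to functions of $y$ of size $O(e^{-k\delta|y|})$, we have $\tilde h=-(\wb-w_\pm)\cdot U$ and
\[
\tilde q=-(\wb-w_\pm)\cdot(f-F)+\bar\mu\ub'\psi/\tb+\bar\kappa\tb'\chi/\tb^2.
\]
Also $|\cD^{1/2}-\fd^{1/2}|^2\ls|\Ub'|^2(\mu\theta+\kappa)$. Hence
\begin{gather*}
|\tilde h|\ls e^{-k\delta|y|}(1+h),\qquad|\tilde q|\ls e^{-k\delta|y|}(1+\hs+\cD),\\
|\cD-\fd|\ls e^{-k\delta|y|}(1+\theta^\beta+\cD).
\end{gather*}
The first of these gives \eqref{jump} and the bound on $O_R^1$. If $N_R\le1$, then $h(y_0)\le1/L$ for some $|y_0|\le L$. Lemma~\ref{lem:osc} then gives $\theta^\beta\ls1+(L+|y|)D$ and $\int_{-R}^R\hs\ls1+RD$. The bound on $O_R^0$ follows, since $R\ge1/\delta$.
\end{proof}

We define the shift by
\begin{equation}\label{shift}
\dot X=-4\delta^{-4}\cK Y,\qquad\cK:=1+|Z|+|O_L^0|+D+N,\qquad X(0)=0.
\end{equation}
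For a given strong solution, the right-hand side is a bounded continuous function of $(t,X)\in[0,T]\times\R$. By Peano's theorem there is a $C^1$ solution, and we fix one. For a global strong solution it extends to $[0,\infty)$.

\subsection{A Priori Estimates}
We collect the good terms in
\[
g(t)=D+N+|\dot XY|.
\]
\begin{prop}\label{prop:ap}
Under the assumptions of Theorem~\ref{thm}, every strong solution on $[0,T]$ satisfies
\[
\cH_L(T)+\frac{\delta^3}2\int_0^Tg\,dt\le\cH_L(0)+\delta^4.
\]
Moreover, $|\dot X|\ls\delta^{-2}(g^{1/2}+g)$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm}}
Since $\int|\Ub-U^s|^2\ls\delta$, \eqref{three} gives
\[
\frac9{10}\int h_\pm-C\delta\le\cH_L\le\frac{11}{10}(1+2\lambda)\int h_\pm+C\delta.
\]
Proposition~\ref{prop:ap} on $[0,t]$ therefore yields \eqref{main1} and $\int_0^tg\ls\delta^{-3}\cE$. The bound on $\int_0^t|\dot X|$ follows from the Cauchy--Schwarz inequality. On the interval between $0$ and $X(t)$ we apply \eqref{three} to the pair $U_-,U_+$, which completes the proof of \eqref{main2}. Scaling gives the estimates for all $\nu$.

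The function $\sqrt{1+|U-U_\pm|^2}-1$ is convex in $U$, and is bounded by $C\eta(U|U_\pm)$ by Lemma~\ref{lem:coer}. So (i) follows from \eqref{main2} and weak lower semicontinuity. For a global solution, $g\in L^1(0,\infty)$. Lemma~\ref{lem:tr} below then shows that $N_R(t)\to0$ for every $R$, which proves (ii).\qed

\section{Estimates near the Shock}\label{sec:core}
The aim of this section is the following lemma.

\begin{lem}\label{lem:core}
At every time, $\dot XY+Z\le-\delta^3g$ and
\begin{equation}\label{Xdot}
|\dot X|\ls\delta^{-2}(g^{1/2}+g),\qquad(1+D+|\dot X|)N\ls\delta^{-2}g.
\end{equation}
If $|Y|\le\delta^2$, then $N\le1$. If $|Y|>\delta^2$, then $\cH_L'\le-\delta^3g$.
\end{lem}

Unless otherwise indicated, integrals in $y$ in this section are over $[-L,L]$. Let $\cA=\int|a'|h$. By \eqref{aprime} and Lemma~\ref{lem:coer}, $|Y-\cA|\ls\frac\delta\lambda(\lambda^{1/2}\cA^{1/2}+\cA)$. Therefore
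\begin{equation}\label{AY}
\lambda^6\delta N\le\cA\ls|Y|+\delta^2/\lambda.
\end{equation}
Suppose that $|Y|\le\delta^2$. Then
\begin{equation}\label{small}
\cA\ls\delta^2/\lambda,\qquad N\ls\delta\lambda^{-7},\qquad h(y_0)\ls\delta^2/\lambda^2\ \text{ for some }|y_0|\le L.
\end{equation}
By \eqref{jr}, \eqref{aprime} and Lemma~\ref{lem:osc}, it follows that
\begin{equation}\label{crude}
\Big|Z+\int_\R a\cD\Big|\ls\lambda\delta\int(\hs+\cD)\ls\lambda\delta\big((1+LD)N+D\big)\ls\delta^2\lambda^{-6}+\delta\lambda^{-7}D.
\end{equation}

\subsection{Leading Order Estimates}
\begin{lem}\label{lem:lead}
If $|Y|\le\delta^2$, then $Z-\delta^{-4}Y^2\le-\delta^3(D+N)$.
\end{lem}
\begin{proof}
If $D\ge\delta^{3/2}$, then \eqref{crude} gives $Z\le-D/2$, and \eqref{small} gives $N\le D/\delta$. The claim follows. So we assume $D\le\delta^{3/2}$. Lemma~\ref{lem:osc} then gives
\[
|\psi|+|\chi|\le\lambda,\qquad\hs\ls h\qquad\text{on }[-L,L].
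\]
The density may still be arbitrarily large or small.

\medskip
\noindent$\bullet$ {\bf Decomposition of the perturbation:} Set
\[
z=\frac1d\Big(\frac{\mu_*r_u}{\theta_*}\psi+\frac{\kappa_*r_\theta}{\theta_*^2}\chi\Big),\qquad n=U-\Ub-z\br,\qquad\fn=\begin{cases}|n|^2&\text{if }|\rho-\bar\rho|\le\varepsilon_0,\\ h&\text{otherwise},\end{cases}
\]
where $\varepsilon_0$ is a small constant, fixed before $\delta_0$. Then $|z|\ls\lambda$ and $h\sim z^2+\fn$. We claim that, for some $c_1>0$,
\begin{align}
q&\ge c_1\fn+\tfrac m3z^3-C(\delta z^2+z^4),\label{pa}\\
\big|h-\tfrac m2z^2\big|&\ls\fn+|z|\fn^{1/2}+\lambda z^2,\label{pb}\\
\big|\wb'\cdot(U-\Ub)+m\delta\zeta'z\big|&\ls\delta\zeta'(\fn^{1/2}+\fn+\delta|z|),\label{pc}\\
\big|\wb'\cdot f(U|\Ub)+\tfrac m2\delta\zeta'z^2\big|&\ls\delta\zeta'(\fn+|z|\fn^{1/2}+\lambda z^2).\label{pd}
\end{align}
If $|\rho-\bar\rho|>\varepsilon_0$, then $1+|U|+|p|\ls h=\fn$. Since $\psi$ is small, $q\ge u_*h/2$, and all four bounds follow.

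Let $|\rho-\bar\rho|\le\varepsilon_0$ and $v=U-\Ub$. Then \eqref{pb}--\eqref{pd} are Taylor expansions, using $\wb'=-\delta\zeta'(H\br+O(\delta))$ and $H\br\cdot D^2f(U_*)(\br,\br)=m$. The differential of $q$ in $U$ is $(w-\wb)^TDf(U)$. So the cubic part of $q$ at $\Ub=U_*$ equals $mz^3/3$ on $v=z\br$, and
\[
q=\tfrac12n\cdot HDf(U_*)n+\tfrac m3z^3+O(\delta|v|^2+|n||v|^2+|v|^4).
\]
Moreover, $z=\ell(v)+O(\delta|v|+|v|^2)$ for a linear form $\ell$ with $\ell(\br)=1$. Thus $\ell(n)=O(\delta|v|+|v|^2)$. As $HDf(U_*)$ is positive definite on $\ker\ell$,
\[
|n|^2\ls n\cdot HDf(U_*)n+\delta^2|v|^2+|v|^4.
\]
Young's inequality now gives \eqref{pa} if $\varepsilon_0$ is small.

\medskip
\noindent$\bullet$ {\bf Change of variable:} We regard $W=-\lambda z/\delta$ as a function of $\zeta\in[\zeta(-L),\zeta(L)]$, and extend it continuously by constants to $[0,1]$. Set
\[
P=\int_0^1W^2d\zeta,\qquad Q=\int_0^1\zeta(1-\zeta)W_\zeta^2d\zeta,\qquad\cG=\int|a'|\fn,\qquad\varpi=\frac{m\delta^3}{2\lambda^2}.
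\]
We denote by $\Err$ any quantity that is $O\big(\lambda^{1/2}(\varpi(P+Q)+\cG+D)\big)$. By \eqref{prof},
\begin{equation}\label{supW}
d\int z_y^2\,dy=(1+O(\delta))\varpi Q,\qquad\text{and hence}\qquad\sup W^2\ls P+Q/\lambda.
\end{equation}
We also have $\sup|W|\ls1/\delta$, while $\{|y|\ge L/2\}$ has $\zeta$-measure $O(e^{-k/(2\lambda)})$. So this set contributes $O(\delta(P+Q)^{1/2})$ to $\int|W|\,d\zeta$, and $O(\delta\min\{1,P+Q\})$ to $\int(W^2+|W|^3)d\zeta$. For this reason the extension and the factor $\varphi_L$ affect only the error terms below. Together with \eqref{small}, it also shows that $P\le C_1$, with $C_1$ independent of $\delta$.

By \eqref{small} and \eqref{supW}, the constant part $\lambda^6\delta$ of $|a'|$ satisfies
\begin{equation}\label{floor}
\begin{gathered}
\lambda^6\delta\int z^2\ls\frac{\delta^2}\lambda\min\{1,\lambda^3(P+Q)\},\\
\lambda^6\delta\int|z|^3\ls\lambda^6\delta(LN)^{1/2}\sup z^2\ls\lambda\varpi(P+Q).
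\end{gathered}
\end{equation}
In particular $\int|a'|z^2\ls\frac{\delta^2}\lambda\min\{1,P+Q\}$, and
\begin{equation}\label{errs}
\delta\cA\ls\delta\cG+\lambda\varpi(P+Q),\qquad\int|a'|z^4\ls\cA\sup z^2\ls\frac\delta{\lambda^2}\varpi(P+Q).
\end{equation}

\noindent$\bullet$ {\bf Estimate of the hyperbolic terms:} By \eqref{pa}, \eqref{floor} and \eqref{errs},
\[
\int a'q\le-c_1\cG+\frac23\varpi\int_0^1W^3d\zeta+\Err.
\]
By \eqref{pd}, $a=1+O(\lambda)$ and $\delta\int\zeta'\fn\le\delta\cG/\lambda$,
\[
-\int a\varphi_L\wb'\cdot f(U|\Ub)=\varpi P+\Err.
\]

\noindent$\bullet$ {\bf Estimate of the diffusion terms:} By \eqref{jr}, \eqref{aprime} and \eqref{errs},
\[
\int(|a'j|+|r|)\ls D^{1/2}(\lambda\delta\cA)^{1/2}+\delta\cA=\Err.
\]
Next, \eqref{AB}, the definition of $z$ and the Cauchy--Schwarz inequality give
\[
d\,z_y^2\le(1+C\lambda)\cD+C\lambda^{-1}|\Ub'|^2h.
\]
Hence $\varpi Q\le D+\Err$ by \eqref{supW}.

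\medskip
\noindent$\bullet$ {\bf Estimate of $Y$:} Let $\mathcal Y=\int_0^1(W^2+2W)d\zeta$. From \eqref{pb}, \eqref{pc}, \eqref{floor} and $\cG\ls\delta^2/\lambda$,
\[
\Big|Y-\frac{m\delta^2}{2\lambda}\mathcal Y\Big|\ls\delta^2(P+Q)^{1/2}+\delta(\cG/\lambda)^{1/2}.
\]
Squaring and dividing by $\delta$, we find $\varpi\mathcal Y^2\le C\delta^{-1}Y^2+\Err$.

\medskip
\noindent$\bullet$ {\bf Conclusion:} Let $b$ be given by Lemma~\ref{lem:KV}. Since $a\ge1$, the above estimates give
\begin{align*}
Z&\le-c_1\cG-\frac b2D+\varpi\Big(P+\frac23\int_0^1W^3d\zeta-\Big(1-\frac b2\Big)Q\Big)+\Err\\
&\le-c_1\cG-\frac b2\big(D+\varpi(P+Q)\big)+C\delta^{-1}Y^2+\Err.
\end{align*}
For small $\delta_0$ the last term is absorbed. Finally, by \eqref{aprime} and \eqref{supW},
\[
N\ls(\lambda^6\delta)^{-1}\cG+L\sup z^2\ls L^2\big(\cG+\varpi(P+Q)\big).
\]
Since $\delta^3L^2=\delta/\lambda^2$ is small, the lemma follows.
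\end{proof}

\subsection{Proof of Lemma~\ref{lem:core}}
By \eqref{shift}, $-\dot XY=|\dot XY|=4\delta^{-4}\cK Y^2$.

Suppose that $|Y|\le\delta^2$. Then $N\le1$ by \eqref{small}, and $\dot XY+Z\le-\delta^3g$ by Lemma~\ref{lem:lead}. By \eqref{crude} and \eqref{OR}, $\cK\ls1+D$. So $|\dot X|\ls\delta^{-4}|Y|+\delta^{-2}D$, which gives the first bound in \eqref{Xdot}. The second follows from $N\le\min\{1,g\}$.

Suppose that $|Y|>\delta^2$. Then $|\dot XY|\ge4\cK$. By \eqref{AY}, $N\le\delta^{-2}|Y|$, and so $|O_L^1|\le|Y|/4$ by \eqref{OR}. Therefore
\[
\dot XY+|Z|+|O_L|\le-\tfrac34|\dot XY|+\cK-D-N\le-\tfrac12g.
\]
As $I_L=0$, this proves both differential inequalities. Finally, $|\dot X|\le\delta^{-2}g$, $|\dot X|N\le\delta^{-2}g$, and $(1+D)N\le\delta^{-2}\cK|Y|\le g$.\qed

\section{Estimates away from the Shock}\label{sec:tail}
\subsection{Transport of the Relative Entropy}
The function $g$ controls the density only on $[-L,L]$. We now show that its time integral controls the density at any distance, with a polynomial loss. Fix an integer $C_0\ge1+2/u_*$.

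\begin{lem}\label{lem:tr}
Let $R\ge L$ and $J=[t_0-C_0R,t_0+C_0R]\subset[0,T]$. If $\varepsilon:=\int_Jg\,dt\le R^{-8}$, then $N_R(t_0)\ls R^6\varepsilon$. In particular, $N_R(t_0)\le1$.
\end{lem}
\begin{proof}
We use repeatedly that $R\ge1/\delta$ is large. We first bound $\int_0^Rh$. Choose $t_1\in[t_0-C_0R,t_0-(C_0-1)R]$ with $N(t_1)\le\varepsilon/R$. For $t_1\le t\le t_0$, set
\[
\xi(t)=L+\int_{t_1}^t\Big(\frac{u_*}2-R^7g\Big)d\tau.
\]
Then $L-1\le\xi\ls R$ and $\xi(t_0)\ge R+1$. Let $\gamma(y)=2(1+y)_+$ for $y\le0$ and $\gamma(y)=1+e^{-k\delta y}$ for $y\ge0$. Define
\[
\vartheta=\min\{1,(\xi(t)-y)_+\},\qquad\omega=\gamma\vartheta,\qquad\cN(t)=\int\omega h\,dy,\qquad\cN_e(t)=\int_{\xi-1}^\xi\gamma h\,dy.
\]
We have $\cN(t_1)\le2\varepsilon/R$ and, by \eqref{bal},
\begin{equation}\label{dN}
\cN'=\dot\xi\,\cN_e+\int\omega_y(q+j-\dot Xh)\,dy+\int\omega(\fs-\cD)\,dy.
\end{equation}
We claim that
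\begin{equation}\label{claim}
\cN'\ls R^6g\qquad\text{whenever }\cN\le1.
\end{equation}
In the proof we bound the last integral in \eqref{dN} only by $\int\omega(|\fs|+\cD)$. We apply Lemma~\ref{lem:osc} on $I=[-1,\xi]$.

\medskip
\noindent$\bullet$ {\bf The case $g\le R^{-6}$:} Since $N\le g$, we can take $\Sigma\ls Rg$. Thus $\psi^2+\chi^2\ls Rg\le R^{-5}$ and $\hs\ls h$ on $I$. By \eqref{Xdot}, $|\dot X|^2\ls R^4g\le R^{-2}$. The definition of $q$, Lemma~\ref{lem:coer} and \eqref{jr} give
\[
q+j-\dot Xh\ge\frac{u_*}2h-C(\psi^2+\cD),\qquad|\fs|\ls|\Ub'|(h+\cD+|\dot X|^2)\qquad\text{on }I.
\]
The interval $[-1,0]$ contributes $O(R^4g)$ to \eqref{dN}. For $y>0$ we have $\omega_y=-|\gamma'|\vartheta-\gamma\mathbf 1_{[\xi-1,\xi]}$ and $|\Ub'|\ls\delta|\gamma'|$. Hence
\[
\cN'\le\Big(\dot\xi-\frac{u_*}2\Big)\cN_e-\Big(\frac{u_*}2-C\delta\Big)\int_0^\xi|\gamma'|\vartheta h\,dy+CR^4g\le CR^4g.
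\]

\noindent$\bullet$ {\bf The case $g>R^{-6}$:} Since $\omega\ge1$ on $[0,L-2]$ and $\cN\le1$, we can take $\Sigma\ls1+RD$. By \eqref{jr}, the two integrals in \eqref{dN} are bounded by
\[
C(1+RD+|\dot X|)\Big(1+\int_Ih\Big)\le C(1+RD+|\dot X|)(2+N+\cN_e).
\]
By \eqref{Xdot}, $1+RD+|\dot X|\ls R^6g$ and $(1+RD+|\dot X|)N\ls R^3g$. Therefore
\[
\cN'\le CR^6g(1+\cN_e)-R^7g\,\cN_e\le CR^6g.
\]

This proves \eqref{claim}. Since $R^6\varepsilon\le R^{-2}$, a continuity argument gives $\cN\ls R^6\varepsilon$ on $[t_1,t_0]$. Thus $\int_0^Rh(t_0)\,dy\ls R^6\varepsilon$.

To bound $\int_{-R}^0h$, we replace $(t,y)$ by $(2t_0-t,-y)$. In the variables $(t,y)$, equation \eqref{bal} reads $h_t+(q+j-\dot Xh)_y=\fs-\cD$. The reflection changes only the sign of the right-hand side, which we did not use. So the same argument applies, now using $g$ on $[t_0,t_0+C_0R]$.
\end{proof}

\subsection{Choice of the Truncation Radius}
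Let $\Gamma=\int_0^Tg\,dt$. From now on $R$ and $R'$ range over $\{2^nL:n\ge0\}$. For $R\ge2L$ and an integer $i\ge0$, we call the interval $[iR,(i+1)R)$ \emph{good} if
\[
J_i:=[(i-C_0)R,(i+1+C_0)R]\subset[0,T]\qquad\text{and}\qquad\int_{J_i}g\,dt\le R^{-8}.
\]
Let $G_R$ be the union of the good intervals. Then $G_{2R}\subset G_R$, the set $G_R$ stays away from $0$ and $T$, and it is empty for $R>T$. The intervals $J_i$ have bounded overlap. So at most $C(1+R^8\Gamma)$ of the intervals meeting $[0,T]$ fail to be good, and
\begin{equation}\label{bad}
|[0,T]\setminus G_R|\ls R^9(1+\Gamma),\qquad\#\{\text{components of }G_R\}\ls R^8(1+\Gamma).
\end{equation}
By Lemma~\ref{lem:tr},
\begin{equation}\label{good}
N_R\le1\ \text{ on }\overline{G_R},\qquad\int_{G_R}N_R\,dt\ls R^7\Gamma.
\end{equation}
Let $R(t)$ be the largest $R\ge2L$ with $t\in G_R$, and let $R(t)=L$ if there is none. The shift \eqref{shift} does not depend on this choice.

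\subsection{Proof of Proposition~\ref{prop:ap}}
The bound on $\dot X$ is in \eqref{Xdot}. For the main inequality we start from the identity
\begin{equation}\label{tele}
\cH_L(T)-\cH_L(0)=\sum_{R\ge L}\int_{\{R(t)=R\}}\cH_R'\,dt-\sum_{R\ge2L}\int_{G_R}(\cH_R-\cH_{R/2})'\,dt,
\end{equation}
in which both sums are finite. We integrate the terms of the second sum over each component of $G_R$. By \eqref{jump}, \eqref{bad} and \eqref{good},
\begin{equation}\label{e1}
\Big|\int_{G_R}(\cH_R-\cH_{R/2})'\,dt\Big|\ls R^9e^{-k\delta R/4}(1+\Gamma).
\end{equation}

Now let $R(t)=R$. If $R=L$ and $|Y|>\delta^2$, then $\cH_R'\le-\delta^3g$ by Lemma~\ref{lem:core}. In all other cases $N_R\le1$, so \eqref{OR} and \eqref{Xdot} apply. Thus, in every case,
\begin{equation}\label{e2}
\cH_R'\le-\delta^3g+|I_R|+CR^3e^{-k\delta R/2}(1+g).
\end{equation}
The set $\{R(t)=R\}$ is disjoint from $G_{2R}$. By \eqref{bad}, the integral over this set of the last term in \eqref{e2} is $O(R^{12}e^{-k\delta R/2}(1+\Gamma))$.

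It remains to estimate $I_R$. We cover $L/2\le|y|\le R$ by the shells $R'/4\le|y|\le R'$ with $2L\le R'\le R$. For each such $R'$ we have $t\in G_{R'}$, hence $N_{R'}\le1$. Lemma~\ref{lem:osc} and \eqref{Xdot} give
\begin{align*}
\int_{-R'}^{R'}\big(\hs+\cD+|\dot X|(h^{1/2}+h)\big)dy&\ls(1+R'D)N_{R'}+D+|\dot X|(R'N_{R'})^{1/2}\\
&\ls R'^3(g+N_{R'}).
\end{align*}
On the shell, $|\fs|$ is at most $Ce^{-k\delta R'/4}$ times this integrand. By \eqref{good},
\begin{equation}\label{e3}
\int_0^T|I_{R(t)}|\,dt\ls\sum_{R'\ge2L}R'^3e^{-k\delta R'/4}\int_{G_{R'}}(g+N_{R'})\,dt\ls\Gamma\sum_{R'\ge2L}R'^{10}e^{-k\delta R'/4}.
\end{equation}
Combining \eqref{tele}--\eqref{e3}, we obtain
\[
\cH_L(T)-\cH_L(0)\le-\delta^3\Gamma+C(1+\Gamma)\sum_{R\ge L}R^{12}e^{-k\delta R/4}.
\]
Since $\delta L=\delta^{-1/20}$, the last term is at most $\delta^4(1+\Gamma)$ when $\delta_0$ is small. As $\Gamma$ is finite, the proposition follows.\qed

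\appendix
\section{Proof of Global Existence}
We prove Proposition~\ref{prop:ex} by the method of Kazhikhov and Shelukhin \cite{KS}; see \cite{UT} for a related radiative model. The standard local theory gives a strong solution. It can be continued as long as its $H^1$ norm stays bounded and $\rho,\theta$ stay bounded away from zero. We establish these bounds on any bounded interval of existence. Here constants may depend on the data, on $\delta$ and on the length of this interval.

By Proposition~\ref{prop:ap} and \eqref{three}, the quantities $X$, $\int_\R h\,dy$ and $\int D\,dt$ are bounded. So every interval of a fixed large length contains a point where $h\le c_0$. Lemma~\ref{lem:osc} gives $\|\theta\|_\infty^\beta+\|u\|_\infty\ls1+D\in L^1_t$, and hence $\iint\fd\ls1$.

Let $x$ now denote the mass coordinate, and let $v=1/\rho$. The equations become
\begin{equation}\label{lag}
v_t=u_x,\qquad u_t+p_x=\mu(\ln v)_{tx},\qquad e_\theta\theta_t+\theta p_\theta u_x=\Big(\frac{\kappa\theta_x}v\Big)_x+\frac{\mu u_x^2}v.
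\end{equation}
For \eqref{rad} we have $vh\gtrsim\psi^2+\Phi(\theta/\tb)+\Phi(v/\bar v)$, where $\Phi(z)=z-1-\ln z$. So $\int_J(u^2+\theta)\ls1$ and $\int_Jv\sim1$ on every unit interval $J$.

\medskip
\noindent$\bullet$ {\bf Bounds on $v$:} We integrate the momentum equation in $t$, and in $x$ within $J$. Since $\|\theta\|_\infty^4\in L^1_t$, there is a function $b_J(t)>0$ such that
\[
v\sim b_J(t)\Pi\quad\text{on }J,\qquad\Pi:=\exp\Big(\frac{R_0}\mu\int_0^t\frac\theta v\,d\tau\Big)\ge1.
\]
Integrating over $J$ gives $1/b_J\sim\int_J\Pi$, and so $\Pi_t\sim\theta\int_J\Pi$. Gronwall's lemma yields $\int_J\Pi\ls1$. Hence $b_J\sim1$, $\Pi\ls1+\int_0^t\|\theta\|_\infty\ls1$, and $v\sim1$.

\medskip
\noindent$\bullet$ {\bf Bounds on $v_x$ and $u_x$:} Let $\tilde u(x)$ be the velocity component of $V$. The shift and the particle displacements are bounded, so $\|u-\tilde u\|_2\ls1$. We have
\[
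\big(\mu(\ln v)_x-(u-\tilde u)\big)_t=p_x,\qquad|p_x|\ls\theta|v_x|+(1+\theta^3)|\theta_x|.
\]
As $\beta\ge8$, we have $(1+\theta^3)^2\ls\kappa/\theta^2$, so the last term is bounded in $L^2_{t,x}$. Gronwall's lemma bounds $v_x$ in $L^\infty_tL^2_x$ and $p_x$ in $L^2_{t,x}$. Multiplying the momentum equation by $-u_{xx}$ and using $\|u_x\|_\infty^2\ls\|u_x\|_2\|u_{xx}\|_2$, we find
\[
\frac d{dt}\|u_x\|_2^2+C^{-1}\|u_{xx}\|_2^2\ls\|p_x\|_2^2+\|u_x\|_2^2.
\]
Thus $u_x$ is bounded in $L^\infty_tL^2_x\cap L^2_tL^\infty_x$.

\medskip
\noindent$\bullet$ {\bf Bounds on $\theta$:} Since $0<p_\theta\ls e_\theta$ and $e_\theta\ge c_v$, the maximum principle in the last equation of \eqref{lag} gives $\theta\sim1$. Let $\Theta=\int_1^\theta\kappa(\theta')\,d\theta'$. Multiplying that equation by $\Theta_t$ gives
\[
\frac d{dt}\int\frac{\Theta_x^2}v\,dx+C^{-1}\|\Theta_t\|_2^2\ls\|u_x\|_\infty\|\Theta_x\|_2^2+\|u_x\|_2^2(1+\|u_x\|_\infty^2).
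\]
So $\theta_x$ is bounded in $L^\infty_tL^2_x$. The $L^2$ bounds follow from the bound on $\int h$, and the proof is complete.\qed

\end{document}
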